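\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}

\title{Dimension at Every Scale under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an effective, all-scales form of the constant dimension theorem of Colding and Naber, with no assumption on volume. A closed $n$-manifold with Ricci curvature bounded below and bounded diameter has lengths $\ell_1\ge\dots\ge\ell_n$ such that, at most points and for all radii at once, a ball of radius $r$ has volume comparable to $\prod_i\min(r,\ell_i)$. On average, the ball is close to a Euclidean ball of dimension $\#\{i:\ell_i>r\}$ at all but boundedly many scales. The main tool is a Carleson estimate for the Hessian of the logarithm of the heat kernel, with a constant that is linear in $n$.
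\end{abstract}

\section{Introduction}
\label{sec:intro}

A lower bound on Ricci curvature limits how fast volume can grow, but it does not prevent a manifold from collapsing. A collapsed manifold appears to have different dimensions at different scales. This paper describes how the apparent dimension depends on the scale and on the point, with bounds that are independent of the amount of collapse.

Two examples show what to expect. In a product of circles of lengths $\ell_1\ge\dots\ge\ell_n$, every ball of radius $r$ has volume comparable to $\prod_i\min(r,\ell_i)$, and it looks $j$-dimensional when $\ell_{j+1}\ll r\ll\ell_j$. In a thin convex spindle of length $1$ and girth $\varepsilon$, the same description holds at most points, with $\ell_1=1$ and $\ell_2=\varepsilon$, but it fails near the tips. We therefore measure the quality of the description point by point.

\begin{defn}
\label{defn:profile}
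Let $M$ be a Riemannian $n$-manifold, let $r_0\in(0,\infty]$, and let $\ell_1\ge\dots\ge\ell_n>0$. The \emph{dimension at scale $r$} determined by these lengths is $j(r):=\#\{i:\ell_i>r\}$. Their \emph{defect} at $x\in M$ is
\[
\Theta(x):=\sup_{0<r<r_0}\left|\log\frac{\vol B(x,r)}{\prod_{i=1}^n\min(r,\ell_i)}\right|.
\]
\end{defn}

The problem is to decide whether a lower Ricci bound alone gives lengths whose defect is bounded at most points, and whether $j(r)$ is then the dimension that one sees at scale $r$. To our knowledge this has been open even for $\Ric\ge0$.

Under nonnegative sectional curvature, Perelman \cite{Per} showed that the total volume is comparable to a product of $n$ lengths, the Urysohn widths. Under a Ricci bound, the structure theory of collapsing concerns limit spaces. Cheeger and Colding \cite{CC1,CC3} proved that almost every point of a limit has Euclidean tangent cones. Colding and Naber \cite{CoN} proved that the dimension of these cones is constant, and compared the volumes of small balls along a geodesic. Mondino and Naber \cite{MN} and Bru\`e and Semola \cite{BS} extended rectifiability and constancy of dimension to $\mathrm{RCD}(K,N)$ spaces. Kapovitch and Wilking \cite{KW} pass from one collapsing scale to the next by rescaling at generic points. These limiting statements do not control the errors that may build up over an unbounded range of scales in a single manifold. The effective theory of Cheeger and Naber \cite{ChN} does sum errors over all scales. It pays for them with the drop of the Bishop--Gromov ratio, however, and so it needs a lower bound on volume.

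We solve the problem for closed manifolds. When $\Ric\ge0$, Theorem~\ref{thm:volume} provides lengths such that, with $r_0=\infty$ and an absolute constant $C$,
\[
\vol\{x:\Theta(x)>\lambda\}\le \frac{Cn^4}{\lambda}\vol M\qquad\text{for all }\lambda>0.
\]
Theorem~\ref{thm:euclid} shows that, for a random point $x$, the expected number of scales at which $B(x,r)$ is not close to a Euclidean ball of dimension $j(r)$ is bounded. Both theorems allow a negative lower Ricci bound, and the constants then also depend on the diameter. The constant in Theorem~\ref{thm:euclid} comes from a compactness argument and is not explicit. We do not claim that the power $n^4$ is optimal.

For example, suppose that $\Ric\ge 0$ and that at half of the points $\vol B(x,r)$ is comparable to a multiple of $r^{5/2}$ for $r_1\le r\le r_2$. Then $r_2/r_1$ is bounded in terms of $n$ and the comparison constant. This holds even though Ricci limit spaces can have fractional Hausdorff dimension \cite{PW}.

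The quantity that replaces the Bishop--Gromov ratio is the Fisher information tensor of the heat kernel $p_t$. After normalization its trace decreases from $n$ towards $0$, so its total drop is at most $n$ however collapsed the manifold is. Theorem~\ref{thm:carleson} shows that this drop controls both the distance of the tensor from a projection and the fluctuation of $\nabla^2\log p_t$. In particular, Hamilton's matrix Harnack inequality \cite{Ham}, which he proved for nonnegative sectional curvature and parallel Ricci tensor, holds under a Ricci bound alone up to a square-summable error.

The Fisher metric of the heat kernel has been studied before, for instance in \cite{ISS}. Heat kernel entropy is a standard substitute for volume \cite{Ni,Bam}, and a volume-corrected version has recently been used on $\mathrm{RCD}$ spaces by Ren \cite{Ren}. We claim no novelty for the facts in Section~\ref{sec:prelim}, which follow from the semigroup method of Bakry, \'Emery and Ledoux \cite{BGL} and the estimates of Li and Yau \cite{LY}. The monotonicity in Proposition~\ref{prop:monotone} is a relative of the single-crossing property of the Gaussian channel \cite{GWSV}.

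The paper is arranged in four further sections. Section~\ref{sec:prelim} collects facts about the heat semigroup, the Fisher tensor and entropy. Section~\ref{sec:carleson} proves the Carleson estimate. Section~\ref{sec:volume} constructs the lengths $\ell_i$ and bounds their defect. Section~\ref{sec:applications} treats the shape of balls, a three-ball inequality, and limit spaces.

\section{Preliminaries}
\label{sec:prelim}

Section~\ref{subsec:heat} recalls the semigroup estimates that we use. Section~\ref{subsec:fisher} introduces the Fisher tensor, and Section~\ref{subsec:entropy} compares entropy with volume.

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$ with $\Ric\ge-K$, where $K\ge0$. We write $\mu:=\vol/\vol M$ and $\bar f:=\int f\,d\mu$. Norms $\|\cdot\|_p$ refer to $\mu$, and $dy$ refers to $\vol$. Set
\[
T:=\frac1{8K}\in(0,\infty],\qquad \beta:=1+\frac K{\lambda_1},
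\]
where $\lambda_1$ is the first positive eigenvalue of $-\Delta$. If $K=0$, then $T=\infty$ and $\beta=1$. In general $\beta$ is bounded in terms of $n$ and $K\operatorname{diam}(M)^2$ \cite{LY80}. The letter $C$ denotes absolute constants, unless a dependence is shown.

\subsection{The Heat Semigroup}
\label{subsec:heat}

Let $P_t=e^{t\Delta}$, with kernel $p_t(x,y)$, and let $\Var_tf:=P_t(f^2)-(P_tf)^2$. Define $c(t):=2\int_0^te^{-2Ks}\,ds$. Then $c'=2-2Kc$, and for $0<t\le T$,
\begin{equation}
\label{eq:c}
2te^{-1/4}\le c(t)\le 2t,\qquad 0\le\frac1{c(t)}-\frac1{2t}\le2K.
\end{equation}
Fix $x$, $t$ and a smooth function $f$. For $0\le s\le t$ put $f_s:=P_{t-s}f$ and $\Gamma_f(s):=e^{2Ks}P_s|\nabla f_s|^2(x)$. Differentiating in $s$ and using Bochner's formula gives
\begin{equation}
\label{eq:BE}
\Gamma_f'(s)\ge2P_s|\nabla^2f_s|^2(x)\ge0,\qquad \Var_tf(x)=\int_0^t\Gamma_f(s)\,dc(s).
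\end{equation}
In particular,
\begin{equation}
\label{eq:poincare}
|\nabla P_tf|^2\le\frac{\Var_tf}{c(t)}\le e^{2Kt}P_t|\nabla f|^2 .
\end{equation}
We also need three classical results.

\begin{thm}
\label{thm:classical}
The following statements hold.
\begin{enumerate}[(i)]
\item \emph{(Domination of the heat kernel on $1$-forms \cite{HSU}.)} There are linear maps $W_s(x,z)\colon T_zM\to T_xM$ of operator norm at most $e^{Ks}$ such that
\[
\nabla P_sf(x)=\int W_s(x,z)\nabla f(z)\,p_s(x,z)\,dz .
\]
\item \emph{(Harnack inequality \cite{LY}.)} A nonnegative solution $u$ of the heat equation satisfies, for $0<s<t$,
\[
u(x,s)\le u(z,t)\,(t/s)^n\exp\Big(\frac{d(x,z)^2}{2(t-s)}+2nK(t-s)\Big).
\]
\item \emph{(Maximal ergodic inequality \cite[VIII.7]{DS}.)} If $f\ge0$ is integrable and $f^*:=\sup_{t>0}\frac1t\int_0^tP_sf\,ds$, then $\mu\{f^*>\lambda\}\le C\bar f/\lambda$.
\end{enumerate}
\end{thm}

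\subsection{The Fisher Tensor}
\label{subsec:fisher}

Write $L_t(x,y):=\log p_t(x,y)$. We identify symmetric $2$-tensors with endomorphisms and use the Hilbert--Schmidt norm.

\begin{defn}
The \emph{Fisher tensor} at time $t$ is
\[
G_t(x):=c(t)\int\nabla_xL_t\otimes\nabla_xL_t\;p_t(x,y)\,dy .
\]
We also set $A_t(x,y):=-c(t)\nabla_x^2L_t(x,y)$ and
\[
k(x,t):=\tr G_t(x),\qquad q(x,t):=\tr\big(G_t-G_t^2\big)(x),
\]
\[
a(x,t):=\int|A_t(x,y)-G_t(x)|^2\,p_t(x,y)\,dy .
\]
\end{defn}

\begin{prop}
\label{prop:monotone}
The tensor $G_t(x)$ is positive definite, and for $\xi\in T_xM$,
\begin{equation}
\label{eq:CR}
\langle G_t(x)^{-1}\xi,\xi\rangle=\min\Big\{\frac{\Var_tf(x)}{c(t)}:\nabla P_tf(x)=\xi\Big\}.
\end{equation}
Moreover, $G_t\le G_s\le\Id$ for $s\le t$, and $G_t(x)\to\Id$ as $t\to0$.
\end{prop}

\begin{proof}
If $\langle G_t(x)v,v\rangle=0$, then $\partial_vp_t(x,\cdot)\equiv0$. Hence $v$ annihilates every eigenfunction of $\Delta$, and so $v=0$.

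The derivative $\partial_vP_tf(x)$ is the covariance of $f$ and $\partial_vL_t(x,\cdot)$ under $p_t(x,y)\,dy$. The Cauchy--Schwarz inequality with $v=G_t^{-1}\xi$ now gives \eqref{eq:CR}, and the minimum is attained at $f=c(t)\partial_vL_t(x,\cdot)$.

Let $f$ be this minimizer. By \eqref{eq:BE}, $\langle G_t^{-1}\xi,\xi\rangle$ is the $dc$-average of the nondecreasing function $\Gamma_f$ over $[0,t]$. The function $f_s$ is admissible in \eqref{eq:CR} at time $s$, and it gives the average of $\Gamma_f$ over $[0,s]$. Thus $G_s^{-1}\le G_t^{-1}$. The bound $G_s^{-1}\ge\Id$ follows from \eqref{eq:poincare}.

Finally, take $n$ functions whose gradients are orthonormal at $x$. For each of them, $\xi_t:=\nabla P_tf(x)\to\nabla f(x)$, and \eqref{eq:CR} and \eqref{eq:poincare} give $\langle(G_t^{-1}-\Id)\xi_t,\xi_t\rangle\to0$. Since $G_t^{-1}-\Id\ge0$, it tends to zero.
\end{proof}

It follows that $0\le k\le n$, that $0\le q\le n/4$, and that $\partial_tk\le0$.

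\begin{lem}
\label{lem:evolution}
With $c=c(t)$,
\begin{align}
c^2\int|\nabla_y\nabla_xL_t|^2\,p_t\,dy&=e^{-2Kt}k-\tfrac c2\,\partial_tk,\label{eq:mixed}\\
\tfrac c2(\partial_t-\Delta)k&\le q-a.\label{eq:kpde}
\end{align}
\end{lem}

\begin{proof}
We have $k/c=\int|\nabla_xp_t|^2/p_t\,dy$. Both $p_t$ and the components of $\nabla_xp_t$ solve the heat equation in $y$, so
\[
(\partial_t-\Delta_y)\big(|\nabla_xp_t|^2/p_t\big)=-2p_t|\nabla_y\nabla_xL_t|^2 .
\]
Integrating in $y$ gives \eqref{eq:mixed}. In the variable $x$, Bochner's formula gives
\[
(\partial_t-\Delta_x)\big(|\nabla_xp_t|^2/p_t\big)=-2p_t\big(|\nabla_x^2L_t|^2+\Ric(\nabla_xL_t,\nabla_xL_t)\big).
\]
Therefore
\[
\tfrac c2(\partial_t-\Delta)k\le(1-Kc)k-\int|A_t|^2p_t\,dy+Kck .
\]
Since $\int\nabla_x^2p_t\,dy=0$, we have $\int A_tp_t\,dy=G_t$. Hence $\int|A_t|^2p_t\,dy=|G_t|^2+a$, and \eqref{eq:kpde} follows.
\end{proof}

\subsection{Entropy and Volume}
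\label{subsec:entropy}

The \emph{entropy} of the heat kernel is $h(x,t):=-\int p_t\log p_t\,dy$. The heat equation in $y$ and in $x$, respectively, gives
\begin{equation}
\label{eq:h}
\partial_th=\int|\nabla_yL_t|^2p_t\,dy=-\int(\Delta_yL_t)\,p_t\,dy,\qquad(\partial_t-\Delta)h=\frac kc .
\end{equation}
When $K=0$ we obtain $2t\,\bar h'(t)=\bar k(t)$, so the mean entropy is concave in $\log t$.

\begin{lem}
\label{lem:entvol}
For $0<t\le T$, we have $|h(x,t)-\log\vol B(x,\sqrt t)|\le Cn\log n$.
\end{lem}

\begin{proof}
Let $V:=\vol B(x,\sqrt t)$. Theorem~\ref{thm:classical}(ii) gives $p_t(x,y)\le e^{Cn}p_{2t}(z,y)$ for $z\in B(x,\sqrt t)$. Integrating in $z$ yields $p_t(x,y)\le e^{Cn}/V$, so $h\ge\log V-Cn$.

Let $\rho:=d(x,\cdot)$. Laplacian comparison gives $\Delta\rho^2\le2n+2\sqrt{nK}\rho\le3n+K\rho^2$ in the sense of distributions, and hence $P_t\rho^2(x)\le4nt$. The Bishop--Gromov inequality gives $\vol B(x,m\sqrt t)\le Vm^ne^{m\sqrt n}$ for $m\ge1$. By Jensen's inequality,
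\[
h\le\frac{P_t\rho^2(x)}t+\log\int e^{-\rho^2/t}dy\le4n+\log\Big(V\sum_{m\ge1}m^ne^{m\sqrt n-(m-1)^2}\Big)\le\log V+Cn\log n.\qedhere
\]
\end{proof}

\section{A Carleson Estimate for the Heat Kernel}
\label{sec:carleson}

The function $q$ measures how far $G_t$ is from an orthogonal projection. The function $a$ measures how far the Hessian of $\log p_t$ is from its mean. We show that both are summable over scales.

\begin{thm}
\label{thm:carleson}
We have
\[
\int_0^T\bar q(t)\,\frac{dt}t\le13n\qquad\text{and}\qquad\int_0^T\bar a(t)\,\frac{dt}t\le14n .
\]
\end{thm}

Both integrals are additive under products of manifolds with $K=0$, and both are positive for a circle. So the linear dependence on $n$ is optimal.

Suppose that $K=0$. Then $A_t\le\Id$ is Hamilton's matrix Harnack inequality, and $A_t\ge0$ is log-concavity of the heat kernel. Since $0\le G_t\le\Id$, each of them fails by at most $|A_t-G_t|$. Thus both hold up to an error whose mean square, integrated over all scales, is at most $14n$.

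The proof rests on the following lemma. It says that a direction which is only partly visible at time $t/4$ must, on average, lose visibility by time $t$.

\begin{lem}
\label{lem:key}
For $0<t\le T$,
\[
\bar q(t/4)\le2\big(\bar k(t/4)-\bar k(t)\big)+\tfrac23\,\bar q(t)-t\,\bar k'(t).
\]
\end{lem}

\begin{proof}
For each $x\in M$, consider the vector-valued function
\[
F^x\colon M\to T_xM,\qquad F^x(y):=c(t)\nabla_xL_t(x,y).
\]
For $0\le\sigma\le t$ put $F^x_\sigma:=P_{t-\sigma}F^x$ and
\[
\gamma(\sigma):=\int e^{2K\sigma}P_\sigma|dF^x_\sigma|^2(x)\,d\mu(x).
\]
Apply \eqref{eq:BE} to the components of $F^x$. It shows that $\gamma$ is nondecreasing. The variances of these components sum to $c(t)k(x,t)$, so it also gives
\begin{equation}
\label{eq:gammamean}
\frac1{c(t)}\int_0^t\gamma\,dc=\bar k(t).
\end{equation}
By the definition of $G_t$ we have $dF^x_0(x)=G_t(x)$, and so $\gamma(0)=\bar k(t)-\bar q(t)$. By \eqref{eq:mixed}, $\gamma(t)=\bar k(t)-\frac12e^{2Kt}c(t)\bar k'(t)$. Hence
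\begin{equation}
\label{eq:gammaosc}
\gamma(t)-\gamma(0)\le\bar q(t)-e^{1/4}\,t\,\bar k'(t).
\end{equation}

Let $s:=t/4$, and define the positive tensor $\Lambda:=(2G_s^{-1}-\Id)^{-1}$. An eigenvalue $g$ of $G_s$ gives the eigenvalue $g/(2-g)\le g-\frac12g(1-g)$ of $\Lambda$. Thus
\begin{equation}
\label{eq:lambda}
\int\tr\Lambda\,d\mu\le\bar k(s)-\tfrac12\bar q(s).
\end{equation}
We now bound the same integral from below.

Fix $\sigma\in\{0,s,2s,3s\}$. Since $F_0^x=P_\sigma F^x_\sigma$, Theorem~\ref{thm:classical}(i) gives
\[
k(x,t)=\tr dF_0^x(x)=\int\big\langle dF^x_\sigma(z),W_\sigma(x,z)\big\rangle\,p_\sigma(x,z)\,dz .
\]
For $\sigma=0$, the integral means evaluation at $z=x$ with $W_0=\Id$. At each $z$,
\[
2\langle dF^x_\sigma,W_\sigma\rangle=2\big\langle dF^x_\sigma\Lambda^{-1/2},W_\sigma\Lambda^{1/2}\big\rangle\le e^{2K\sigma}\big|dF^x_\sigma\Lambda^{-1/2}\big|^2+\tr\Lambda .
\]
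Since $F^x_\sigma=P_sF^x_{\sigma+s}$, formula \eqref{eq:CR} at the point $z$ gives
\[
\big|dF^x_\sigma\Lambda^{-1/2}\big|^2=2\big|dF^x_\sigma G_s^{-1/2}\big|^2-|dF^x_\sigma|^2\le\frac{2\Var_sF^x_{\sigma+s}}{c(s)}-|dF^x_\sigma|^2,
\]
where the variance is summed over components.

Integrate these inequalities against $p_\sigma(x,z)\,dz\,d\mu(x)$. The tensor $\Lambda(z)$ does not depend on $x$, and $P_\sigma$ preserves $\mu$, so the term $\tr\Lambda$ contributes $\int\tr\Lambda\,d\mu$. By \eqref{eq:BE},
\[
\int P_\sigma\big(\Var_sF^x_{\sigma+s}\big)(x)\,d\mu(x)=\int_\sigma^{\sigma+s}\gamma\,dc .
\]
Also $c(\sigma+s)-c(\sigma)=e^{-2K\sigma}c(s)$. Writing $\gamma_\sigma$ for the $dc$-average of $\gamma$ over $[\sigma,\sigma+s]$, we obtain
\[
2\bar k(t)\le\int\tr\Lambda\,d\mu+2\gamma_\sigma-\gamma(\sigma).
\]

Average over the four values of $\sigma$ with weights $w_\sigma:=(c(\sigma+s)-c(\sigma))/c(t)$. These satisfy $w_\sigma\le e^{1/4}/4<1/3$, and $\sum w_\sigma\gamma_\sigma=\bar k(t)$ by \eqref{eq:gammamean}. Since $\gamma_\sigma\le\gamma(\sigma+s)$,
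\[
\int\tr\Lambda\,d\mu\ge\sum_\sigma w_\sigma\gamma(\sigma)\ge\bar k(t)-\tfrac13\big(\gamma(t)-\gamma(0)\big).
\]
Combine this with \eqref{eq:gammaosc} and \eqref{eq:lambda}, and use $\frac23e^{1/4}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:carleson}]
Take $0<4\epsilon<b\le T$ with $b$ finite, and let $S:=\int_\epsilon^b\bar q\,dt/t$. Integrate Lemma~\ref{lem:key} against $dt/t$ over $[4\epsilon,b]$. Since $\bar q\le n/4$, and $\bar k$ is nonincreasing with values in $[0,n]$, we get
\[
S-\tfrac n4\log4\le2n\log4+\tfrac23S+n .
\]
Thus $S\le13n$, and we let $\epsilon\to0$ and $b\to T$. Integrating \eqref{eq:kpde} over $M$ gives $\bar a\le\bar q-t\bar k'$, which yields the second bound.
\end{proof}

\section{Volume Profile Theorem}
\label{sec:volume}

We now construct the lengths. Let $g_1(x,t)\ge\dots\ge g_n(x,t)$ be the eigenvalues of $G_t(x)$. By Proposition~\ref{prop:monotone}, each is nonincreasing in $t$ and tends to $1$ as $t\to0$. If $K=0$, each tends to $0$ as $t\to\infty$, because $p_t$ converges exponentially fast to a constant.

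\begin{defn}
\label{defn:lengths}
Set $t_i(x):=\sup\{t<T:g_i(x,t)>\frac12\}$. Let $t_i$ be the least median of $t_i(\cdot)$ with respect to $\mu$, and let $\ell_i:=\sqrt{t_i}$. For $0<t<T$ put
\[
\nu(x,t):=\#\{i:t_i(x)>t\},\qquad N(t):=\#\{i:t_i>t\}.
\]
\end{defn}

\begin{thm}
\label{thm:volume}
Let $\Theta$ be the defect of these lengths, with $r_0=\sqrt T$. For every $\lambda>0$,
\[
\mu\{x:\Theta(x)>\lambda\}\le\frac{C\beta n^4}\lambda .
\]
\end{thm}

The proof has three steps. We show that the entropy at $x$ grows at the rate $\nu(x,t)$, that the entropy varies little with $x$, and that consequently $t_i(x)$ varies little with $x$.

Since $\nu$ counts the eigenvalues of $G_t$ above $\frac12$, and $\min(g,1-g)\le2g(1-g)$ on $[0,1]$, we have
\begin{equation}
\label{eq:knu}
|k-\nu|\le2q .
\end{equation}

\begin{lem}
\label{lem:slope}
The function $\cA(x):=\int_0^T\big(2t\,\partial_th(x,t)-\nu(x,t)\big)^2\,dt/t$ satisfies $\bar\cA\le Cn^2$.
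\end{lem}

\begin{proof}
At time $t$, write $k=k(\cdot,t)$ and split
\[
c\,\partial_th-\nu=(c\,\partial_th-P_tk)+(P_tk-k)+(k-\nu).
\]
By \eqref{eq:h} and the symmetry of $p_t$, the first term equals
\[
\int\tr\big(A_t(y,x)-G_t(y)\big)\,p_t(x,y)\,dy .
\]
Its squared $L^2$ norm is therefore at most $n\bar a(t)$.

By \eqref{eq:kpde}, $\Delta k\ge\partial_tk-2q/c$, and the right side is nonpositive. As $\Delta k$ has mean zero, $\|\Delta k\|_1\le-2\bar k'+4\bar q/c$. Since $|P_tk-k|\le n$,
\[
\|P_tk-k\|_2^2\le nt\|\Delta k\|_1\le Cn(\bar q-t\bar k').
\]
By \eqref{eq:knu}, $\|k-\nu\|_2^2\le2n\bar q$. Theorem~\ref{thm:carleson} now gives $\int_0^T\|c\,\partial_th-\nu\|_2^2\,dt/t\le Cn^2$. To finish, write
\[
2t\,\partial_th-\nu=\frac{2t}c\,(c\,\partial_th-\nu)+\Big(\frac{2t}c-1\Big)\nu,
\]
and note that $0\le2t/c-1\le4Kt$ by \eqref{eq:c}.
\end{proof}

The next lemma is an $L^2$ counterpart of the comparison of volumes along geodesics in \cite{CoN}.

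\begin{lem}
\label{lem:variance}
For $0<t\le T$, we have $\|h(\cdot,t)-\bar h(t)\|_2\le Cn\sqrt\beta$.
\end{lem}

\begin{proof}
Write $h=h(\cdot,t)$. By \eqref{eq:poincare}, for each $x$ the bilinear form
\[
B_x(f,\varphi):=e^{2Kt}P_t\langle\nabla f,\nabla\varphi\rangle(x)-\langle\nabla P_tf,\nabla P_t\varphi\rangle(x)
\]
is positive semidefinite. Take $\varphi=\varphi_x:=L_t(x,\cdot)$. Then
\[
P_t\langle\nabla f,\nabla\varphi_x\rangle(x)=-P_t\Delta f(x),\qquad\nabla P_t\varphi_x(x)=-\nabla h(x),\qquad B_x(\varphi_x,\varphi_x)\le e^{2Kt}\partial_th(x,t).
\]
The first two identities give $\int B_x(f,\varphi_x)\,d\mu(x)=-\int\Delta f\cdot P_th\,d\mu$. By \eqref{eq:h}, the mean of $\partial_th$ is at most $n/c(t)$. If $f$ has coefficients $f_\lambda$ in an orthonormal basis of eigenfunctions, then
\[
\int B_x(f,f)\,d\mu(x)=\sum_\lambda\lambda\big(e^{2Kt}-e^{-2\lambda t}\big)f_\lambda^2\le2te^{2Kt}\sum_\lambda\lambda(K+\lambda)f_\lambda^2\le2te^{2Kt}\beta\|\Delta f\|_2^2 .
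\]
The Cauchy--Schwarz inequality and \eqref{eq:c} now give
\[
\Big|\int\Delta f\cdot P_th\,d\mu\Big|^2\le3\beta n\|\Delta f\|_2^2 .
\]
Choosing $f$ with $\Delta f=P_th-\bar h$, we get $\|P_th-\bar h\|_2^2\le3\beta n$.

Apply this bound at time $t/2$. The lemma follows, because by \eqref{eq:h}
\[
0\le h(\cdot,t)-P_{t/2}h(\cdot,t/2)=\int_{t/2}^t\frac{P_{t-\tau}k(\cdot,\tau)}{c(\tau)}\,d\tau\le Cn.\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:concentration}
For each $i$, we have $\int|\log(t_i(x)/t_i)|\,d\mu(x)\le C\beta n^2$. Consequently,
\begin{equation}
\label{eq:constant}
\int\!\!\int_0^T\big(|\nu(x,t)-N(t)|+|k(x,t)-N(t)|\big)\,\frac{dt}t\,d\mu(x)\le C\beta n^3 .
\end{equation}
\end{prop}

\begin{proof}
Let $u\ge C_0\beta n^2$, where $C_0$ is a large absolute constant. We estimate the measure of $E_u:=\{x:t_i(x)>t_ie^u\}$. If $E_u$ is nonempty, then $t_ie^u<T$. Put
\[
Z(x):=2h(x,t_ie^u)-2h(x,t_i)=\int_{t_i}^{t_ie^u}2t\,\partial_th(x,t)\,\frac{dt}t .
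\]
By Lemma~\ref{lem:variance}, $\|Z-\bar Z\|_2\le Cn\sqrt\beta$.

If $t_i(y)\le t_i$, then $\nu(y,t)\le i-1$ on the interval of integration, and so $Z(y)\le(i-1)u+\sqrt{u\cA(y)}$. Such points $y$ have measure at least $\frac12$. By Lemma~\ref{lem:slope} and Chebyshev's inequality, one of them has $\cA(y)\le Cn^2$ and $|Z(y)-\bar Z|\le Cn\sqrt\beta$. If $C_0$ is large enough, it follows that $\bar Z\le(i-\frac12)u$.

If $x\in E_u$, then $\nu(x,t)\ge i$ on the same interval, and so $Z(x)\ge iu-\sqrt{u\cA(x)}$. Thus either $\cA(x)\ge u/16$ or $Z(x)-\bar Z\ge u/4$. Therefore
\[
\mu(E_u)\le\mu\{\cA\ge u/16\}+\frac{C\beta n^2}{u^2}.
\]

The set $\{x:t_i(x)<t_ie^{-u}\}$ obeys the same bound. To see this, define $Z$ using the interval $[t_ie^{-u},t_i]$. The points with $t_i(y)\ge t_i$ force $\bar Z\ge(i-\frac12)u$, while every point of the set has $Z(x)\le(i-1)u+\sqrt{u\cA(x)}$.

Integrating both tail bounds in $u$ and using Lemma~\ref{lem:slope} proves the first claim. For \eqref{eq:constant}, observe that
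\[
\int_0^T|\nu(x,t)-N(t)|\,\frac{dt}t\le\sum_i|\log(t_i(x)/t_i)|,
\]
and apply \eqref{eq:knu} and Theorem~\ref{thm:carleson}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Define
\[
\theta(x,t):=h(x,t)-\frac12\sum_i\log\min(t,t_i),\qquad e(x,t):=|k(x,t)-N(t)|,
\]
and let $S(x):=\int_0^Te(x,t)\,dt/t$. By \eqref{eq:constant}, $\bar S\le C\beta n^3$. By Lemma~\ref{lem:entvol},
\[
\Theta(x)\le\sup_{t<T}|\theta(x,t)|+Cn\log n .
\]
Very small balls have almost Euclidean volume, so the same lemma gives $|\theta(\cdot,\epsilon)|\le Cn\log n$ for all sufficiently small $\epsilon$.

By \eqref{eq:h}, $(\partial_t-\Delta)\theta=k/c-N/(2t)$ except at the times $t_i$. By \eqref{eq:c}, this is at most $e/t+2nK$ in absolute value. Duhamel's formula from time $\epsilon$ gives
\[
|\theta(x,t)|\le Cn\log n+\int_0^tP_{t-\tau}e(\cdot,\tau)(x)\,\frac{d\tau}\tau .
\]
Since $e\le n$, the range $t/n\le\tau\le t$ contributes at most $n\log n$. For $\tau\le t/n$ and $t\le t'\le t+t/n$, Theorem~\ref{thm:classical}(ii) gives $P_{t-\tau}e(\cdot,\tau)\le CP_{t'}e(\cdot,\tau)$. So the remaining range contributes at most $CP_{t'}S(x)$ for every such $t'$. Averaging over $t'$ bounds it by $CnS^*(x)$.

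We have shown that $\Theta\le Cn\log n+CnS^*$. For $\lambda\ge2Cn\log n$ the theorem follows from Theorem~\ref{thm:classical}(iii). For smaller $\lambda$ it is trivial after enlarging the constant.
\end{proof}

\section{Applications}
\label{sec:applications}

We give three consequences. The first concerns the shape of balls, the second the growth of their volume, and the third limit spaces.

\subsection{Euclidean balls without a lower volume bound}

Let $B^j(r)$ denote the Euclidean $j$-ball of radius $r$, which is a point when $j=0$. Note that $j(r)=N(r^2)$.

\begin{thm}
\label{thm:euclid}
For every $\varepsilon>0$,
\[
\int_0^{\sqrt T}\mu\Big\{x:d_{GH}\big(B(x,r),B^{j(r)}(r)\big)\ge\varepsilon r\Big\}\,\frac{dr}r\le C(n,\varepsilon)\,\beta .
\]
\end{thm}

We use the following form of the almost splitting theorem of Cheeger and Colding \cite{CC0}; see also \cite[Section 3]{BNS}. The gradient and Hessian bounds that are often included among its hypotheses hold on a smaller ball, by the Cheng--Yau estimate and Bochner's formula.

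\begin{thm}
\label{thm:splitting}
There is $\rho=\rho(n)>0$ such that for each $\varepsilon>0$ there is $\eta=\eta(n,\varepsilon)>0$ with the following property. Suppose that $\Ric\ge-\eta$, that $b\colon B(x,1)\to\R^j$ is harmonic, and that each $|\langle\nabla b_\alpha,\nabla b_{\alpha'}\rangle-\delta_{\alpha\alpha'}|$ has average at most $\eta$ on $B(x,1)$. Then $B(x,\rho)$ is $\varepsilon$-close, in the pointed Gromov--Hausdorff distance, to a ball of radius $\rho$ in $\R^j\times Y$ for some metric space $Y$.
\end{thm}

\begin{lem}
\label{lem:criterion}
For each $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)\in(0,1)$ with the following property. If $K\le\delta/8$, $j\in\{0,\dots,n\}$, and
\[
\int_\delta^{1/\delta}\Big(q+|k-j|+(2t\,\partial_th-j)^2\Big)(x,t)\,\frac{dt}t\le\delta,
\]
then $d_{GH}(B(x,1),B^j(1))<\varepsilon$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $\delta\to0$ and $j$ fixed. Normalize their measures so that $B(x,1)$ has mass one, and pass to a pointed measured limit $(X,x,\fm)$. All limits below are taken along this sequence. For fixed $r$, the hypothesis gives $h(x,r^2)-h(x,1)\to j\log r$. By Lemma~\ref{lem:entvol},
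\begin{equation}
\label{eq:lower}
\fm\big(\overline B(x,r)\big)\ge r^j/C(n)\qquad\text{for all }r>0.
\end{equation}

We claim that $X$ splits off $\R^j$. Assume that $j\ge1$, and fix $R\ge1$. Choose $t\in[4R^2,8R^2]$ with $q(x,t)+|k(x,t)-j|\to0$. Then $j$ eigenvalues of $G_t(x)$ tend to $1$. Let $v$ be a unit vector in the span of their eigenvectors, and put $f^v:=c(t)\partial_vL_t(x,\cdot)$.

The nondecreasing function $\Gamma_{f^v}$ starts at $|G_tv|^2\to1$, and its $dc$-average over $[0,t]$ is $\langle G_tv,v\rangle\le1$. So it tends to $1$ uniformly on $[0,t/2]$. By \eqref{eq:BE}, there is $\sigma\in[R^2,2R^2]$ such that, uniformly in $v$,
\[
P_\sigma|\nabla^2f^v_\sigma|^2(x)\to0,\qquad P_\sigma|\nabla f^v_\sigma|^2(x)\to1 .
\]
The second inequality in \eqref{eq:poincare}, applied to the Lipschitz function $|\nabla f^v_\sigma|$, then gives $P_\sigma(|\nabla f^v_\sigma|-1)^2(x)\to0$. On $B(x,R)$ we have the lower bound $p_\sigma(x,\cdot)\ge1/(C(n)\vol B(x,R))$ \cite{LY}. Let $u_1,\dots,u_j$ be the functions $f^v_\sigma$ for an orthonormal basis of vectors $v$. By polarization, the averages over $B(x,R)$ of
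\[
|\langle\nabla u_\alpha,\nabla u_{\alpha'}\rangle-\delta_{\alpha\alpha'}|\qquad\text{and}\qquad|\nabla^2u_\alpha|^2
\]
tend to zero.

If $B(x,R)$ were all of $M$ along a subsequence, then $\lambda_1$ would be bounded below, contradicting $\lambda_1\|\nabla u_1\|_2^2\le\|\Delta u_1\|_2^2$. So $B(x,R)\ne M$ eventually, and the Dirichlet--Poincar\'e inequality holds on $B(x,R/4)$ with a uniform constant. Let $b_\alpha$ be harmonic on this ball with the boundary values of $u_\alpha$. Then the average of $|\nabla(b_\alpha-u_\alpha)|^2$ tends to zero.

By Theorem~\ref{thm:splitting}, the ball of radius $\rho R/4$ about $x$ in $X$ is isometric to a ball in a product with $\R^j$. Letting $R\to\infty$, we get $X=\R^j\times Y$, with $x=(0,y)$. The measure splits too, as $\fm=\mathcal L^j\otimes\fm_Y$ \cite{CC1,Gig}. For $j=0$ we simply take $Y=X$.

By \eqref{eq:lower}, $\fm_Y$ has an atom at $y$. But $\fm_Y$ is doubling, and a doubling measure has atoms only at isolated points. Since $Y$ is a length space, it is a point. Thus $X=\R^j$, a contradiction.
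\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let $E:=q+|k-N|+(2t\,\partial_th-N)^2$. We have
\[
(2t\,\partial_th-N)^2\le2(2t\,\partial_th-\nu)^2+2n|\nu-N| .
\]
Thus Theorem~\ref{thm:carleson}, Lemma~\ref{lem:slope} and \eqref{eq:constant} give $\int_0^T\bar E\,dt/t\le C\beta n^4$.

Take $\delta$ from Lemma~\ref{lem:criterion}. Discard the radii $r$ for which $[\delta r^2,r^2/\delta]$ contains $T$ or one of the $t_i$. They have $dr/r$-measure at most $(n+1)\log(1/\delta)$. For every other $r<\sqrt T$, we have $Kr^2\le\delta/8$, and $N=j(r)$ on this interval. Rescale the metric so that $r$ becomes $1$, and apply Lemma~\ref{lem:criterion}. Every $x$ in the set to be estimated must satisfy
\[
\int_{\delta r^2}^{r^2/\delta}E(x,t)\,\frac{dt}t>\delta .
\]
By Markov's inequality and Fubini's theorem, these radii contribute at most $C\beta n^4\delta^{-1}\log(1/\delta)$.
\end{proof}

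\subsection{A three-ball inequality}

The function $\sum_i\log\min(r,\ell_i)$ is concave in $\log r$. So Theorem~\ref{thm:volume} has the following consequence, in which the constant does not depend on the ratio of the radii.

\begin{cor}
\label{cor:three}
Let $\lambda>0$. For all $x$ outside a set of $\mu$-measure at most $C\beta n^4/\lambda$, and for all $r_1,r_2<\sqrt T$,
\[
\vol B(x,r_1)\cdot\vol B(x,r_2)\le e^{4\lambda}\big(\vol B(x,\sqrt{r_1r_2})\big)^2 .
\]
\end{cor}

\begin{rem}
The exceptional set cannot be removed, here or in Theorem~\ref{thm:volume}, even for convex surfaces. Take the spindle $ds^2+\varepsilon^2\sin^2s\,d\varphi^2$, with its tips smoothed at a scale much smaller than $\varepsilon$, and a point at distance $\varepsilon$ from a tip. The balls of radii $\varepsilon^2$, $\varepsilon$ and $1$ about this point have areas comparable to $\varepsilon^4$, $\varepsilon^3$ and $\varepsilon$. So the inequality would require a constant of order $1/\varepsilon$.
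\end{rem}

\subsection{Comparison with the theory of limit spaces}

Finally, we indicate how the known statement for limits is contained in Theorem~\ref{thm:volume}. Let $(X,\fm)$ be a measured Gromov--Hausdorff limit of closed $n$-manifolds $M_m$ with normalized volume, $\Ric\ge-1$ and diameter at most $D$. Pass to a subsequence along which each length $\ell_i(M_m)$ converges, and let $j$ be the number of positive limits.

Fix $\lambda$. In the comparisons below, the constants depend only on $n$, $D$ and $\lambda$. At a point with $\Theta\le\lambda$, taking $r=\sqrt T/2$ and using the Bishop--Gromov inequality shows that $\vol M_m$ is comparable to $\prod_i\ell_i(M_m)$. Hence the normalized volume of $B(x,r)$ is comparable to $\prod_i\min(r/\ell_i(M_m),1)$ at every such point, for all $r<\sqrt T$. These bounds pass to a Hausdorff limit of the sets $\{\Theta\le\lambda\}$, which has $\fm$-measure at least $1-C(n,D)/\lambda$. Letting $\lambda\to\infty$, we find that
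\[
0<\liminf_{r\to0}\frac{\fm(B(x,r))}{r^j}\le\limsup_{r\to0}\frac{\fm(B(x,r))}{r^j}<\infty\qquad\text{for $\fm$-almost every }x .
\]
Thus the single dimension of $X$ provided by \cite{CC3,CoN} is the number of lengths that do not collapse.

\end{document}
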